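\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cp}{\G\ltimes C(\Om)}
\newcommand{\mcC}{\mathcal C}
\newcommand{\mcE}{\mathcal E}
\newcommand{\mcH}{\mathcal H}
\newcommand{\mcN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Principal series for hyperbolic groups]
{Principal series and absolutely continuous spectrum for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

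\begin{abstract}
Let $\G$ be a non-elementary hyperbolic group and $\mu$ a symmetric
probability measure whose support is finite and generates $\G$. For free
groups, convolution by $\mu$ can be analysed explicitly on a tree. We give a
substitute for this analysis, valid for every $\G$ near the top $\rho$ of the
spectrum. The Green function is holomorphic in $\sqrt{z-\rho}$. Hence the
spectrum is purely absolutely continuous on an interval ending at $\rho$, and
the local limit theorem has a complete asymptotic expansion. The corresponding
part of the regular representation is a direct integral of pairwise
inequivalent irreducible representations, each with two inequivalent perfect
boundary realizations.
\end{abstract}

\keywords{Irreducible unitary representations, Hyperbolic groups, Boundary
realization, Plancherel formula, Absolutely continuous spectrum}
\subjclass{43A65, 22D10, 20F67, 47A10, 60B15}

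\maketitle

\section{Introduction}

Let $\G$ be a non-elementary hyperbolic group with Gromov boundary $\Om$. Let
$\mu$ be a symmetric probability measure whose support is finite and generates
$\G$. Write $Pg=g*\mu$ for $g\in\ell^2(\G)$, and $\rho=\|P\|<1$. Following
Kuhn and Steger \cite{KS01}, a \emph{boundary realization} of a unitary
representation $(\pi,\mcH)$ of $\G$ consists of
\begin{itemize}
\item[$\bullet$] a representation of the crossed product $\cp$ on a space $\mcH'$;
\item[$\bullet$] a $\G$-equivariant isometry $\mcH\to\mcH'$ whose range
generates $\mcH'$ under $C(\Om)$.
\end{itemize}
The realization is \emph{perfect} when the isometry is onto.

Suppose for a moment that $\G$ is free and that $\mu$ is carried by the
generators. Fig\`a-Talamanca and Picardello \cite{FTP} and Fig\`a-Talamanca
and Steger \cite{FTS} diagonalized $P$ and found that
\begin{itemize}
\item[$\bullet$] its spectrum is absolutely continuous;
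\item[$\bullet$] the generalized eigenspaces are irreducible representations
of $\G$, the \emph{principal series}, and they decompose the regular
representation;
\item[$\bullet$] away from the endpoints of the spectrum, each of them has two
perfect boundary realizations.
\end{itemize}
The multiplicative representations of \cite{KS04} generalize this series.
Their irreducibility and their realizations are determined by Kuhn, Saliani
and Steger in \cite{KSS16,KSS20}, in the second paper with the help of
\cite{HKS}. The answer depends on the growth of
$$\sum_{x\in\G}|\langle\pi(x)v,v\rangle|^2e^{-\eps|x|}\qquad(\eps\to0).$$
This growth is $1/\eps$ inside the principal series and $1/\eps^3$ at its
endpoints.

These constructions use the fact that deleting an edge disconnects a tree.
They extend to virtually free groups \cite{IKS}. For general hyperbolic groups
one has the irreducible boundary representations of Bader and Muchnik
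\cite{BM}, Garncarek \cite{Ga} and Boyer and Garncarek \cite{BG}, which
correspond to the endpoints. For lattices one can also restrict
representations of the ambient Lie group \cite{CS}. Neither construction
diagonalizes $P$.

The spectral theory of $P$ shows the same gap. On a free group the Green
function is algebraic \cite{Ao,La}. On a hyperbolic group the strongest result
known to us is the local limit theorem
$\mu^{*n}(e)\sim C\rho^nn^{-3/2}$ of Gou\"ezel and Lalley \cite{GL} and
Gou\"ezel \cite{G14}. It gives the asymptotic spectral mass of
$[\rho-\eps,\rho]$, but not the spectral type. As far as we know, the existence
of absolutely continuous spectrum was open even for the standard Cayley graph
of a closed surface group.

We show that the three features listed above hold for every $\G$ and every
$\mu$, on some interval $I=[\rho-s_0^2,\rho]$ with $s_0>0$.
\begin{itemize}
\item[$\bullet$] All the matrix entries of $(z-P)^{-1}$ extend holomorphically
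in $s=\sqrt{z-\rho}$ to one disc around $s=0$ (Theorem \ref{continuation}).
\item[$\bullet$] The interval $I$ lies in the spectrum, and $P$ is purely
absolutely continuous on $I$. The density is $\sqrt{\rho-\la}$ times a
positive analytic function, and $\mu^{*n}$ has an asymptotic expansion to all
orders (Theorem \ref{spectrum}).
\item[$\bullet$] The part of the regular representation lying over $I$ is a
direct integral of pairwise inequivalent irreducible representations $\pi_t$,
$0<t<s_0$. Each has growth $1/\eps$ and two inequivalent perfect boundary
realizations (Theorems \ref{irreducible} and \ref{plancherel}).
\end{itemize}
Our $s_0$ is not effective, and we say nothing about the rest of the spectrum.
We also do not classify all the boundary realizations of $\pi_t$.

On a free group the Green function is a product along a word, and the factors
solve finitely many algebraic equations \cite{La}. We replace the product by
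the exponential of a function with H\"older gradient, and the algebraic system
by one holomorphic equation in a Banach space. The main point is that this
equation remains Fredholm at $z=\rho$. We prove this through an inequality of
Lasota--Yorke type, whose input is Gou\"ezel's uniform Ancona inequality. The
passage from a Fredholm equation to an analytic curve is borrowed from
analytic bifurcation theory \cite{BT}. Away from the edge of the spectrum,
analytic dependence of Martin kernels was obtained in \cite{G17}. The idea of
proving irreducibility with the resolvent comes from \cite{FTS}.

\section{Preliminary}

Let $A$ be the support of $\mu$, let $|x|$ be the word length with respect to
$A$, and let $d(x,y)=|x^{-1}y|$. Put
$$(x|y)_p=\tfrac12\bigl(d(p,x)+d(p,y)-d(x,y)\bigr),\qquad (x|y)=(x|y)_e,$$
and fix $\delta$ such that $(x|y)\ge\min\{(x|w),(w|y)\}-\delta$ for all
$x,y,w$. The definitions give
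\begin{align}
(y|y')_p&=(y|y')+|p|-(p|y)-(p|y'),\label{base}\\
(p|y)&\le\min\{|p|,(w|y)\}\quad\text{if $p$ is on a geodesic from $e$ to $w$.}
\label{mono}
\end{align}
Gromov products extend, up to bounded errors, to the compactification
$\overline\G=\G\cup\Om$. The action of $\G$ on $\Om$ is minimal. The letters
$C,c$ denote positive constants which may vary, and $\asymp$ means equality up
to such factors. A function $f$ on $\G$ is \emph{symmetric} if
$f(x^{-1})=f(x)$.

\begin{defn}
For $\alpha>0$, let $\mcC^\alpha$ be the Banach algebra of functions
$\psi:\G\to\C$ with finite norm
$$\|\psi\|_\alpha=\|\psi\|_\infty+[\psi]_\alpha,\qquad
[\psi]_\alpha=\sup_{y,y'}e^{\alpha(y|y')}|\psi(y)-\psi(y')|.$$
For $a\in A$ put $D_au(y)=u(a^{-1}y)-u(y)$. Let $\mcE^\alpha$ be the Banach
space of functions $u:\G\to\C$ with finite norm
$\|u\|=|u(e)|+\max_a\|D_au\|_\alpha$.
\end{defn}

Elements of $\mcC^\alpha$ extend continuously to $\overline\G$. By the
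Arzel\`a--Ascoli theorem the inclusion $\mcC^\alpha\subset\ell^\infty(\G)$ is
compact. For small $\alpha$ the space $\mcC^\alpha$ contains the Lipschitz
functions of a visual metric, so it is dense in $C(\overline\G)$.

\begin{lem}\label{cross}
Let $u\in\mcE^\alpha$. Then $|u(y)|\le\|u\|(1+|y|)$. If $(w|y)\le r$ and
$(w|y')\le r$, then
\begin{equation}\label{crosseq}
|u(w^{-1}y)-u(y)-u(w^{-1}y')+u(y')|\le C\|u\|\,e^{\alpha(r-(y|y'))}.
\end{equation}
In particular, if $(w|y)\le r$,
\begin{equation}\label{additive}
|u(w^{-1}y)-u(w^{-1})-u(y)|\le C\|u\|\,e^{\alpha r}.
\end{equation}
\end{lem}
\begin{proof}
Let $w_i=a_1\cdots a_i$ be a geodesic from $e$ to $w$. Then
$$u(w^{-1}y)-u(y)=\sum_iD_{a_{i+1}}u(w_i^{-1}y).$$
Taking $y=e$ gives the first assertion. The left side of \eqref{crosseq} is at
most $\|u\|\sum_ie^{-\alpha(y|y')_{w_i}}$. By \eqref{base} and \eqref{mono},
$$(y|y')_{w_i}\ge(y|y')+i-2\min\{i,r\}=(y|y')-r+|i-r|,$$
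which proves \eqref{crosseq}. For \eqref{additive} take $y'=e$.
\end{proof}

Fix a geodesic $e=y_0,\dots,y_N=y$. To each $w\in\G$ attach
$$j=\lfloor(w|y)\rfloor,\qquad x=y_j^{-1}w.$$
We call $(j,x)$ the \emph{coordinates of $w$ relative to $y$}. They determine
$w$.

\begin{lem}\label{tripod}
One has $|x|\le|w|-j+2\delta$. If $u\in\mcE^\alpha$ and $f=e^u$ is symmetric,
then for $0\le i\le N$
\begin{equation}\label{tripodeq}
|f(y_i^{-1}w)|\asymp|f(y_i^{-1}y_j)f(x)|,\qquad
\Bigl|\frac{f(w^{-1}y)}{f(y)}\Bigr|\asymp\Bigl|\frac{f(x)}{f(y_j)}\Bigr|.
\end{equation}
The constants depend on $u$ only through a bound for $\|u\|$.
\end{lem}
\begin{proof}
Hyperbolicity gives $(y_j|w)\ge j-\delta$. This is the bound on $|x|$. By
\eqref{base} it also gives $(e|w)_{y_j}\le\delta$ and
$(y|w)_{y_j}\le\delta+1$. By \eqref{mono}, applied with base point $y_j$, we
get $(y_i|w)_{y_j}\le\delta+1$ for every $i$. The first estimate now follows
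from \eqref{additive}. For the second, take $i=N$ and use
$|f(y)|\asymp|f(y_j)f(y_j^{-1}y)|$.
\end{proof}

For $z$ outside the spectrum of $P$, the \emph{Green function} is
$F_z=(z-P)^{-1}\delta_e$. It is symmetric and commutes with $\mu$. Left
convolution by $F_z$ inverts $g\mapsto zg-\mu*g$ on $\ell^2(\G)$. For real
$\la>\rho$,
$$F_\la=\sum_{n\ge0}\la^{-n-1}\mu^{*n}>0,$$
and this series defines $F_\rho$ too. Call $\mu$ \emph{aperiodic} if
$\mu^{*n}(e)>0$ for some odd $n$. We use the following results.

\begin{thm}[{Gou\"ezel \cite[Theorems 1.1 and 2.9]{G14}}]\label{gouezel}
\leavevmode
\begin{itemize}
\item[a)] $\mu^{*n}(e)\sim C\rho^nn^{-3/2}$, along all $n$ if $\mu$ is
aperiodic and along even $n$ otherwise. In particular $F_\rho$ is finite.
\item[b)] There is $\beta>0$ such that the functions $\log F_\la$,
$\rho\le\la\le1$, form a bounded subset of $\mcE^\beta$.
\end{itemize}
\end{thm}

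Part b) combines the trivial bound $\mu(a)F_\la(a^{-1}y)\le\la F_\la(y)$ with
the strong uniform Ancona inequality for the points $e,a,y,y'$, which reads
$$\Bigl|\frac{F_\la(a^{-1}y)/F_\la(y)}{F_\la(a^{-1}y')/F_\la(y')}-1\Bigr|
\le Ce^{-\beta(y|y')}\qquad(\rho\le\la\le1).$$
Part a) gives, as $\la\downarrow\rho$,
\begin{equation}\label{eta}
\eta_\la:=\|F_\la\|_2^2=\sum_n(n+1)\la^{-n-2}\mu^{*n}(e)\sim c\,(\la-\rho)^{-1/2}.
\end{equation}

We also use Haagerup's inequality \cite{H}, proved for hyperbolic groups in
\cite{dlH}. If $\pi$ is \emph{tempered}, that is, weakly contained in the
regular representation, and $g$ is supported on $\{|x|=n\}$, then
\begin{equation}\label{haagerup}
\|\pi(g)\|\le C(1+n)^C\|g\|_2.
\end{equation}

From now on fix $\alpha<\beta$ so small that $\mcC^\alpha$ is dense in
$C(\overline\G)$. Write $\mcC=\mcC^\alpha$ and $\mcE=\mcE^\alpha$.

\begin{lem}\label{green}
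The map $\la\mapsto\log F_\la$ is continuous from $[\rho,1]$ to $\mcE$.
Moreover
$$F_\rho(x)\le Ce^{-c|x|},\qquad\sum_xF_\rho(x)^2e^{-\alpha|x|}<\infty.$$
\end{lem}
\begin{proof}
The map is pointwise continuous and bounded in $\mcE^\beta$. By compactness,
each $\la\mapsto D_a\log F_\la$ is continuous for the supremum norm.
Continuity in $\mcE$ then follows from
$[\psi]_\alpha\le(2\|\psi\|_\infty)^{1-\alpha/\beta}[\psi]_\beta^{\alpha/\beta}$.

Since $F_\rho(e)<\infty$, the vectors $(\la-P)^{-1/2}\delta_e$ converge in
$\ell^2(\G)$ as $\la\downarrow\rho$. So $F_\rho$ is a coefficient of the
regular representation. By \eqref{haagerup}, $\sum_{|x|=n}F_\rho(x)^2$ grows
at most polynomially, which gives the last assertion. Also $F_\rho$ vanishes
at infinity. By \eqref{additive}, $F_\rho(xy)\le CF_\rho(x)F_\rho(y)$ whenever
$|xy|=|x|+|y|$. These two facts give the exponential decay.
\end{proof}

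\section{The Green Function at the Edge of the Spectrum}

Define a holomorphic map $\mcN:\C\times\mcE\to\mcC$ by
$$\mcN(z,u)=z-\sum_a\mu(a)e^{D_au}-e^{-u(e)}\delta_e
=e^{-u}\bigl(ze^u-\mu*e^u-\delta_e\bigr).$$
Then $\mcN(\la,\log F_\la)=0$ for $\rho\le\la\le1$. The derivative in $u$ at
this point is the operator $L_\la:\mcE\to\mcC$ given by
$$L_\la v=\frac{\la F_\la v-\mu*(F_\la v)}{F_\la}.$$
By Lemma \ref{green} it depends continuously on $\la\in[\rho,1]$ in operator
norm.

\subsection{The Linearized Equation}
The norm of $L_\la^{-1}$ blows up as $\la\downarrow\rho$. The next estimate
shows that the blow-up involves only the supremum norm of the right-hand side.

\begin{prop}\label{tame}
For $\rho<\la\le1$ the operator $L_\la$ is invertible, and
\begin{equation}\label{tameeq}
\|L_\la^{-1}\psi\|\le C[\psi]_\alpha+C\eta_\la\|\psi\|_\infty
\end{equation}
with $C$ independent of $\la$.
\end{prop}
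\begin{proof}
Write $F=F_\la$ and $\eta=\eta_\la$. For $\rho<\la'<\la$ the series gives
$F(y)\le(\la'/\la)^{|y|}F_{\la'}(y)$. Hence $Fv\in\ell^2(\G)$ for every
$v\in\mcE$, and so $L_\la$ is injective.

Given $\psi\in\mcC$, define $v$ by $Fv=F*(F\psi)$, that is,
\begin{equation}\label{inverse}
v(y)=\sum_wW(w,y)\,\psi(w^{-1}y),\qquad W(w,y)=\frac{F(w)F(w^{-1}y)}{F(y)}.
\end{equation}
Then $\la Fv-\mu*(Fv)=F\psi$, so it remains to bound $\|v\|$. Since
$F(e)\ge1$, we have $|v(e)|\le\eta\|\psi\|_\infty$. Fix $a\in A$. Replacing
$w$ by $a^{-1}w$ in the sum for $v(a^{-1}y)$, we find
$$D_av(y)=\sum_wW(w,y)\,Q(w,y)\,\psi(w^{-1}y),$$
where $Q(w,y)=\exp\bigl(D_a\log F(w)-D_a\log F(y)\bigr)-1$.

Let $(j,x)$ be the coordinates of $w$ relative to $y$. By Theorem
\ref{gouezel} and Lemma \ref{tripod}, uniformly in $\la$,
\begin{equation}\label{WQ}
\begin{gathered}
W(w,y)\asymp F(x)^2,\qquad |Q(w,y)|\le Ce^{-\beta j},\\
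|Q(w,y)-Q(w,y')|\le Ce^{-\beta(y|y')}.
\end{gathered}
\end{equation}
Summing over $x$ and $j$ gives $\|D_av\|_\infty\le C\eta\|\psi\|_\infty$.

Now let $n=(y|y')$. We estimate $D_av(y)-D_av(y')$ in two parts.

Suppose first that $(w|y)\ge n-\delta$. Then $(w|y')\ge n-2\delta$. By
\eqref{WQ}, applied to $y$ and to $y'$, these $w$ contribute at most
$C\eta e^{-\beta n}\|\psi\|_\infty$ to each of the two sums.

Suppose next that $(w|y)<n-\delta$. Then $(w|y')\le(w|y)+\delta$. Inequality
\eqref{crosseq}, with exponent $\beta$, gives
$$|W(w,y')-W(w,y)|\le Ce^{-\beta(n-j)}W(w,y).$$
By \eqref{base} and Lemma \ref{tripod}, $(y|y')_w\ge n-j+|x|-C$. Therefore
$$|\psi(w^{-1}y)-\psi(w^{-1}y')|\le C[\psi]_\alpha e^{-\alpha(n-j+|x|)}.$$
Combining these bounds with \eqref{WQ}, the terms of index $w$ in the two sums
differ by at most
$$CF(x)^2\Bigl(e^{-\beta j}e^{-\alpha(n-j+|x|)}[\psi]_\alpha
+e^{-\beta n}\|\psi\|_\infty\Bigr).$$
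Sum over $0\le j\le n$ and over $x$. Since $\alpha<\beta$ and $F\le F_\rho$,
the result is at most
$$Ce^{-\alpha n}[\psi]_\alpha\sum_xF_\rho(x)^2e^{-\alpha|x|}
+C(n+1)e^{-\beta n}\eta\|\psi\|_\infty.$$
The series converges by Lemma \ref{green}. So
$[D_av]_\alpha\le C[\psi]_\alpha+C\eta\|\psi\|_\infty$, as required.
\end{proof}

\begin{prop}\label{fredholm}
The operator $L_\rho$ is Fredholm of index zero.
\end{prop}
\begin{proof}
Put $T=(L_\rho-L_\la)L_\la^{-1}$, so that $L_\rho=(1+T)L_\la$. Since
$\|L_\rho-L_\la\|\to0$, inequality \eqref{tameeq} allows us to fix $\la>\rho$
with
$$\|T\psi\|_\alpha\le\tfrac12\|\psi\|_\alpha+C'\|\psi\|_\infty.$$
For $0\le\theta\le1$ it follows that
$$\|\psi\|_\alpha\le2\|(1+\theta T)\psi\|_\alpha+2C'\|\psi\|_\infty.$$
The inclusion $\mcC\subset\ell^\infty(\G)$ is compact, so each $1+\theta T$
has closed range and finite-dimensional kernel. The index of a semi-Fredholm
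operator is locally constant \cite[Chapter IV, \S5]{Ka}. Hence $1+T$ is
Fredholm of index zero.
\end{proof}

\subsection{Analytic Continuation}
A dot will denote the derivative in $s$.

\begin{thm}\label{continuation}
There are $s_0>0$ and a holomorphic map $s\mapsto u_s\in\mcE$, defined near
the disc $|s|\le2s_0$, such that the functions $f_s=e^{u_s}$ satisfy:
\begin{itemize}
\item[a)] $f_s=F_{\rho+s^2}$ when $\re s>0$;
\item[b)] $f_s$ is symmetric, $u_{\bar s}=\overline{u_s}$, and
$\mu*f_s=(\rho+s^2)f_s-\delta_e$;
\item[c)] $\re\dot u_s(y)\le-c(1+|y|)$ for all $y\in\G$.
\end{itemize}
\end{thm}
\begin{proof}
\emph{Step 1: a Puiseux expansion.} Let $d=\dim\ker L_\rho$. Apply the
Lyapunov--Schmidt reduction: solve the component of $\mcN=0$ along the range
of $L_\rho$ by the implicit function theorem. We obtain holomorphic maps $h$
and $g$, defined near $(\rho,0)\in\C\times\C^d$, with values in $\mcE$ and
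$\C^d$ respectively. The zeros of $\mcN$ near $(\rho,\log F_\rho)$ are the
points $(z,h(z,\zeta))$ with $g(z,\zeta)=0$. At such a point,
$\partial_\zeta g$ is invertible if $\partial_u\mcN$ is injective.

The set
$$Z=\{g=0\}\setminus\{\det\partial_\zeta g=0\}$$
is a complex curve on which $z$ is a local coordinate. By Lemma \ref{green}
and Proposition \ref{tame}, the solutions $(\la,\log F_\la)$, with $\la>\rho$
close to $\rho$, give an arc in $Z$ which tends to $(\rho,0)$.

The closure of a difference of analytic sets is analytic, so $\overline Z$ is
an analytic set of pure dimension one. Near $(\rho,0)$ it is a finite union of
branches which meet only at that point, and each branch has a Puiseux
parametrization \cite[\S\S5--6]{Ch}. Our arc lies on one branch. Parametrize
this branch so that $z=\rho+\sigma^q$ and the arc corresponds to $\sigma>0$.
Replacing $\sigma$ by $\sigma^2$ if necessary, assume $q=2m$. We obtain a
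holomorphic map $U$, from a disc around $0$ to $\mcE$, with
$$\mcN(\rho+\sigma^{2m},U(\sigma))=0,\qquad
U(\sigma)=\log F_{\rho+\sigma^{2m}}\quad(\sigma>0).$$

\emph{Step 2: only square roots occur.} Differentiating the equation gives
$\partial_\la\log F_\la=-L_\la^{-1}\one$. By \eqref{eta} and \eqref{tameeq},
\begin{equation}\label{invnorm}
\|L_\la^{-1}\|\le C(\la-\rho)^{-1/2}.
\end{equation}
Integrating, $\|U(\sigma)-U(0)\|\le C\sigma^m$ for $\sigma>0$. So the Taylor
series of $U-U(0)$ has no term of degree less than $m$.

Let $\xi^m=1$ and $\sigma>0$. Put $v=U(\xi\sigma)-U(\sigma)$ and
$\la=\rho+\sigma^{2m}$. The terms of degree $m$ cancel, so
$\|v\|=O(\sigma^{m+1})$. Both $U(\xi\sigma)$ and $U(\sigma)$ are zeros of
$\mcN(\la,\cdot)$, so Taylor's formula gives $\|L_\la v\|\le C\|v\|^2$. By
\eqref{invnorm},
$$\|v\|\le C\sigma^{-m}\|v\|^2\le C\sigma\|v\|.$$
Thus $v=0$ for small $\sigma$, and $U$ is a holomorphic function of
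$s=\sigma^m$. This defines $u_s$.

When $\re s>0$, the point $\rho+s^2$ lies outside $(-\infty,\rho]$, hence
outside the spectrum. Assertions a) and b) hold for small $s>0$, and follow in
general by analytic continuation.

\emph{Step 3: the derivative.} We use an estimate of the kind found in
\cite{GL}. Let $\la>\rho$, and let $(j,x)$ be the coordinates of $w$ relative
to $y$. By \eqref{tripodeq}, the exponential decay of $F_\rho$, and
\eqref{WQ},
$$\sum_{i=0}^{|y|}F_\la(y_i^{-1}w)^2\le CF_\la(x)^2\le CW(w,y).$$
Summing over $w$ and using \eqref{inverse}, we get
$(1+|y|)\eta_\la\le C(L_\la^{-1}\one)(y)$. So for $s>0$,
$$\dot u_s(y)=-2s\,(L_{\rho+s^2}^{-1}\one)(y)\le-c\,s\,\eta_{\rho+s^2}(1+|y|).$$
Let $s\to0$ and use \eqref{eta} to obtain c) at $s=0$. Since
$|\dot u_s(y)-\dot u_0(y)|\le C|s|(1+|y|)$, assertion c) holds on a small
disc.
\end{proof}

Put
$$p_t(y)=\frac{f_{-it}(y)-f_{it}(y)}{2\pi i}.$$
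This is a real, odd, analytic function of $t$. Its derivative at $t=0$ is
$-f_0(y)\dot u_0(y)/\pi$, which is positive. Shrink $s_0$ so that
$s_0^2<\rho$ and $p_t(e)>0$ for $0<t\le s_0$. Let $I=[\rho-s_0^2,\rho]$, and
let $E$ be the spectral resolution of $P$.

\begin{thm}\label{spectrum}
The interval $I$ lies in the spectrum of $P$, and $P$ is purely absolutely
continuous on $I$. On $I$ one has
\begin{equation}\label{density}
\langle E(d\la)\delta_e,\delta_y\rangle=p_{\sqrt{\rho-\la}}(y)\,d\la
=\sqrt{\rho-\la}\;q_y(\la)\,d\la,
\end{equation}
where $q_y$ is real analytic, $q_y(\rho)>0$, and $q_e>0$.

Moreover there are numbers $c_k(y)$, with $c_0(y)>0$, such that for every $K$
$$\mu^{*n}(y)=\rho^nn^{-3/2}\Bigl(\sum_{k<K}c_k(y)n^{-k}+O(n^{-K})\Bigr).$$
If $\mu$ is not aperiodic, $n$ is restricted to the parity of $|y|$.
\end{thm}
\begin{proof}
The function $z\mapsto F_z(y)$ is the Cauchy transform of the measure in
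\eqref{density}. By Theorem \ref{continuation} it extends continuously to $I$
from the upper and from the lower half-plane. Its boundary values at
$\la=\rho-t^2$ are $f_{it}(y)$ and $f_{-it}(y)$ respectively. Stieltjes
inversion gives \eqref{density}. Since $P$ commutes with left translations,
every $\delta_y$ has the same spectral measure as $\delta_e$. These vectors
span a dense subspace, so $P$ is purely absolutely continuous on $I$.

Suppose $b=\mu^{*n}(e)>0$ for some odd $n$. The operator $P^n-b$ has a
nonnegative symmetric matrix, so its norm is the top of its spectrum, namely
$\rho^n-b$. Hence $-\rho$ is not in the spectrum of $P$. In
$\mu^{*n}(y)=\int\la^n\langle E(d\la)\delta_e,\delta_y\rangle$, the complement
of $I$ therefore contributes $O(\rho_1^n)$ with $\rho_1<\rho$. Watson's lemma,
applied to the integral over $I$, gives the expansion.

If $\mu$ is not aperiodic, multiplication by $(-1)^{|y|}$ conjugates $P$ to
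$-P$. Then $I$ and $-I$ contribute equally when $n$ has the parity of $|y|$,
and the same argument applies.
\end{proof}

\begin{rem}
Suppose $\G$ acts properly and vertex-transitively on a connected locally
finite graph, with base vertex $o$. Let $\mu$ be uniform on the set of $x$
such that $xo$ is adjacent to $o$. The normalized adjacency operator is then
the restriction of $P$ to a reducing subspace, and $P$ vanishes on the
complement. So the adjacency operator also has purely absolutely continuous
spectrum near its top. This covers all regular tessellations of the hyperbolic
plane by compact polygons.
\end{rem}

\section{Boundary Representations}

We keep the following notation for the rest of the paper.
\begin{itemize}
\item[$\bullet$] $0<t<s_0$ and $\la=\rho-t^2$. Constants may depend on $t$.
\item[$\bullet$] For small $\eps>0$, $z=\rho+(\eps+it)^2$. Thus
$F_z=f_{\eps+it}$, $\im z=2t\eps$ and $z-\la=\eps(\eps+2it)$.
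\item[$\bullet$] $k_s(x,y)=f_s(x^{-1}y)/f_s(y)$.
\end{itemize}
Since $u_s\in\mcE$, each $k_s(x,\cdot)$ extends to a nowhere vanishing
continuous function on $\overline\G$, which depends continuously on $s$ in the
supremum norm. For $\om\in\Om$,
\begin{equation}\label{cocycle}
k_s(xx',\om)=k_s(x,\om)k_s(x',x^{-1}\om),\qquad
\sum_a\mu(a)k_s(a,\om)=\rho+s^2.
\end{equation}
Integrating $\dot u_s$ and using Theorem \ref{continuation} c), we get
\begin{equation}\label{damping}
e^{-C\eps(1+|y|)}|f_{it}(y)|\le|F_z(y)|\le e^{-c\eps(1+|y|)}|f_{it}(y)|.
\end{equation}
The resolvent identity gives
$\|F_z\|_2^2=|\im F_z(e)|/\im z\le C/\eps$. Using the left half of
\eqref{damping} and rescaling $\eps$, we obtain
\begin{equation}\label{abel}
\sum_y|f_{\pm it}(y)|^2e^{-\eps|y|}\le C/\eps.
\end{equation}

We now imitate Patterson's construction of conformal measures. Put
$\varphi_t=p_t/p_t(e)$.

\begin{prop}\label{measure}
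There is a probability measure $m_t$ on $\Om$ such that
$$x_*m_t=|k_{it}(x,\cdot)|^2m_t,\qquad
\varphi_t(x)=\int k_{\pm it}(x,\om)\,dm_t(\om).$$
The function $\varphi_t$ is a pointwise limit of positive definite
coefficients of the regular representation.
\end{prop}
\begin{proof}
By the resolvent identity,
$$\frac{\im z}{\pi}\sum_yF_z(x^{-1}y)\overline{F_z(y)}
=\frac{F_{\bar z}(x)-F_z(x)}{2\pi i}\longrightarrow p_t(x).$$
This proves the last assertion. The left side is the integral of
$k_{\eps+it}(x,\cdot)$ against the measure $\pi^{-1}(\im z)|F_z|^2$ on $\G$.
Let $p_t(e)m_t$ be a weak limit point of these measures on $\overline\G$. The
mass of each point of $\G$ tends to zero, so $m_t$ is carried by $\Om$. The
two formulas follow in the limit. The choice of sign is irrelevant because
$\varphi_t$ is real.
\end{proof}

\begin{defn}
Let $\pi_t^\pm$ be the representations of $\cp$ on $L^2(\Om,m_t)$ in which
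$C(\Om)$ acts by multiplication and
$$\bigl(\pi_t^\pm(x)g\bigr)(\om)=k_{\pm it}(x,\om)\,g(x^{-1}\om).$$
\end{defn}
By \eqref{cocycle} and Proposition \ref{measure}, the operators
$\pi_t^\pm(x)$ are unitary, and
\begin{equation}\label{eigen}
\pi_t^\pm(\mu)\one=\la\one,\qquad
\langle\pi_t^\pm(x)\one,\one\rangle=\varphi_t(x).
\end{equation}

Fix $\gamma\in\G$ of infinite order, with attracting point $\gamma^+$. The
\emph{period}
$$\ell(s)=\lim_n\bigl(u_s(\gamma^{n-1})-u_s(\gamma^n)\bigr)
=-\lim_nu_s(\gamma^n)/n$$
is holomorphic and satisfies $e^{\ell(s)}=k_s(\gamma,\gamma^+)$. It is real
for real $s$, and $\ell'(0)>0$ by Theorem \ref{continuation} c). Shrink $s_0$
for the last time, so that the odd function $t\mapsto\im\ell(it)$ is injective
on $(-s_0,s_0)$ and takes values in $(-\pi,\pi)$.

The next proof is a version of Liv\v sic's regularity argument.

\begin{lem}\label{rigidity}
Let $|t'|<s_0$ and $K=k_{it}k_{it'}$. Let $\sigma$ be a complex measure on
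$\Om$ with $x_*\sigma=K(x,\cdot)\sigma$ for all $x\in\G$. If $t'\ne-t$, then
$\sigma=0$. If $t'=-t$, then $\sigma$ is a multiple of $m_t$.
\end{lem}
\begin{proof}
Assume $\sigma\ne0$. Put $\tau=|\sigma|$ if $t'\ne-t$, and
$\tau=|\sigma|+m_t$ if $t'=-t$. Then $x_*\tau=|K(x,\cdot)|\tau$, and $\tau$
has full support by minimality. Write $\sigma=h\tau$ with $|h|\le1$, and put
$\theta=K/|K|$. Then
\begin{equation}\label{phase}
h(x^{-1}\om)=\theta(x,\om)h(\om)\qquad\text{$\tau$-almost everywhere.}
\end{equation}
We claim that $h$ has a continuous representative.

For a large constant $D$, put
$$B_y=\{\om\in\Om:(\om|y^{-1})\le D\},\qquad O_y=yB_y.$$
The shadows $O_y$ with $|y|=n$ cover $\Om$, with multiplicity bounded
independently of $n$, and their diameters tend to zero \cite{Co}. Fix two
nonempty open subsets of $\Om$ with disjoint closures. If $D$ is large, every
$B_y$ contains one of them. Inequality \eqref{crosseq}, applied to
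$u_{it}+u_{it'}$, gives
\begin{equation}\label{distortion}
\Bigl|\log\frac{K(y^{-1},\om)}{K(y^{-1},\om')}\Bigr|\le Ce^{-\alpha(\om|\om')}
\qquad(\om,\om'\in B_y).
\end{equation}

Let $b$ be continuous, with $|b|\le1$ and $\int|h-b|\,d\tau\le\eps$. Summing
over the shadows of level $n$, we find one of positive measure on which the
$\tau$-average of $|h-b|$ is at most $C\eps$. When $n$ is large, $b$ is almost
constant on this shadow. So there are $y_n\in\G$ and numbers $|b_n|\le1$ such
that the average of $|h-b_n|$ over $O_{y_n}$ tends to zero.

By \eqref{distortion}, $|K(y_n^{-1},\cdot)|$ varies by a bounded factor on
$B_{y_n}$. Changing variables and using \eqref{phase}, we get
$$\int_{B_{y_n}}\bigl|\theta(y_n^{-1},\om)h(\om)-b_n\bigr|\,d\tau(\om)
\longrightarrow0.$$
Along a subsequence, the sets $B_{y_n}$ contain a fixed nonempty open set $V$.
The functions $b_n\overline{\theta(y_n^{-1},\cdot)}$ are equicontinuous on $V$
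by \eqref{distortion}. Hence $h$ agrees almost everywhere on $V$ with a
continuous function. By \eqref{phase} the same is true on every translate of
$V$, and these translates cover $\Om$. This proves the claim.

Now \eqref{phase} holds everywhere, so $|h|$ is a nonzero constant by
minimality. Taking $x=\gamma$ and $\om=\gamma^+$ gives
$\im\ell(it)+\im\ell(it')\in2\pi\mathbb Z$. By the choice of $s_0$, this
forces $t'=-t$. In that case $\theta=1$, so $h$ is constant and $\sigma$ is a
multiple of $|\sigma|+m_t$. The same argument applies to the density of $m_t$
with respect to $\tau$, so $\sigma$ is a multiple of $m_t$.
\end{proof}

The lemma yields the orthogonality relations we need. For $0<|t'|<s_0$, define
measures on $\overline\G\times\overline\G$ by
$$\kappa_\eps^{t'}=\eps\sum_yF_z(y)f_{it'}(y)\,\delta_{(y,y^{-1})}.$$

\begin{prop}\label{orthogonality}
The measures $\kappa_\eps^{t'}$ have bounded total variation as $\eps\to0$. If
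$t'\neq-t$, they tend weakly to zero. If $t'=-t$, every weak limit point is a
multiple of $m_t\otimes m_t$.
\end{prop}
\begin{proof}
The bound follows from \eqref{damping}, \eqref{abel} and the Cauchy--Schwarz
inequality. Let $\kappa$ be a limit point. It is carried by $\Om\times\Om$. It
is invariant under exchange of the two factors, because each $f_s$ is
symmetric.

For $g,h\in C(\overline\G)$ and $x\in\G$, a change of variable gives
$$\int g(x\,\cdot)\otimes h\,d\kappa_\eps^{t'}
=\eps\sum_yg(y)h(y^{-1}x)\,k_{\eps+it}(x,y)k_{it'}(x,y)\,F_z(y)f_{it'}(y).$$
Also $h(y^{-1}x)-h(y^{-1})\to0$ as $|y|\to\infty$. So, for each $h$, the
measure $g\mapsto\kappa(g\otimes h)$ satisfies the hypothesis of Lemma
\ref{rigidity}. That lemma and the symmetry of $\kappa$ finish the proof.
\end{proof}

\section{$\G$-irreducibility of the Principal Series}

Let $\pi_t$ be the representation of $\G$ obtained by restricting $\pi_t^+$ to
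the closed span of $\pi_t^+(\G)\one$. It is tempered by Proposition
\ref{measure}. By \eqref{haagerup}, \eqref{damping} and \eqref{abel}, for
every bounded $\psi$ and every tempered $\pi$ the series
$\sum_y\psi(y)F_z(y)\pi(y)$, summed over spheres, converges in norm. For
$\psi=\one$ its sum is $(z-\pi(\mu))^{-1}$.

\begin{prop}\label{cyclic}
The vector $\one$ is cyclic in $L^2(\Om,m_t)$ for $\pi_t^+(\G)$ and for
$\pi_t^-(\G)$.
\end{prop}
\begin{proof}
The two cases are complex conjugate, so consider $\pi_t^+$. For
$\psi\in\mcC$, the vector
$$g_\eps=(z-\la)\sum_w\psi(w)F_z(w)\,\pi_t^+(w)\one$$
lies in the space of $\pi_t$. We show that $g_\eps\to\psi$ in $L^2(\Om,m_t)$.
This suffices, because $\mcC$ is dense in $C(\overline\G)$.

Fix $\om\in\Om$, and let $y$ tend to $\om$ along a geodesic ray $(y_j)$. The
coordinates $(j,x)$ of $w$ relative to $y$ eventually stop changing, since
$(w|y)$ is nondecreasing and bounded. By \eqref{tripodeq} and \eqref{damping},
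$$|F_z(w)k_{it}(w,\om)|\le C\Bigl|\frac{F_z(y_j)}{f_{it}(y_j)}\Bigr|\,
|F_z(x)f_{it}(x)|\le Ce^{-c\eps j}|F_z(x)f_{it}(x)|.$$
By \eqref{abel}, the sum over the $w$ with a given $j$ is therefore at most
$Ce^{-c\eps j}/\eps$. So the series for $g_\eps$ also converges absolutely at
every point.

When $\psi=\one$ we have $g_\eps=\one$, by \eqref{eigen}. Hence, for general
$\psi$ and almost every $\om$,
\begin{equation}\label{error}
g_\eps(\om)-\psi(\om)
=(z-\la)\sum_w\bigl(\psi(w)-\psi(\om)\bigr)F_z(w)k_{it}(w,\om).
\end{equation}
Since $|\psi(w)-\psi(\om)|\le Ce^{-\alpha j}$, the terms with $j\ge J$ have
total absolute value at most $Ce^{-\alpha J}$, uniformly in $\eps$ and $\om$.
In particular \eqref{error} is uniformly bounded.

Choose $\chi\in C(\overline\G)$, with $0\le\chi\le1$, which vanishes near
$\om$ and equals $1$ at every $w$ with $j<J$. The function
$$\Theta(w)=\frac{k_{it}(w,\om)}{f_{it}(w)}
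=\lim_{y\to\om}\frac{f_{it}(y^{-1}w)}{f_{it}(y)f_{it}(w)}$$
extends continuously to $\overline\G\setminus\{\om\}$, by \eqref{crosseq}. Up
to an error $Ce^{-\alpha J}$, the right side of \eqref{error} equals
$$(\eps+2it)\int\bigl(\chi\,(\psi-\psi(\om))\,\Theta\bigr)\otimes\one\;
d\kappa_\eps^{t}.$$
This tends to zero by Proposition \ref{orthogonality}, because $t\ne-t$. As
$J$ is arbitrary, the right side of \eqref{error} tends to zero for every
$\om$. Dominated convergence finishes the proof.
\end{proof}

\begin{thm}\label{irreducible}
The representations $\pi_t$, $0<t<s_0$, have the following properties.
\begin{itemize}
\item[$\bullet$] They are irreducible and pairwise inequivalent.
\item[$\bullet$] $\pi_t^+$ and $\pi_t^-$ give perfect boundary realizations of
$\pi_t$, and they are inequivalent as representations of $\cp$.
\item[$\bullet$] $\sum_x|\varphi_t(x)|^2e^{-\eps|x|}\asymp1/\eps$ as
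$\eps\to0$.
\end{itemize}
\end{thm}
\begin{proof}
Let $0<t'<s_0$ and $\pi=\pi_{t'}$. Let $\Pi$ be the projection onto the
eigenspace of $\pi(\mu)$ for the eigenvalue $\la=\rho-t^2$. The point $z$
tends to $\la$ nontangentially, so by the spectral theorem
$(z-\la)(z-\pi(\mu))^{-1}\to\Pi$ strongly. Hence
\begin{equation}\label{projection}
\langle\Pi\,\pi(x)\one,\pi(x')\one\rangle
=2it\lim_{\eps\to0}\eps\sum_yF_z(y)\,\varphi_{t'}(x'^{-1}yx).
\end{equation}
The function $\varphi_{t'}$ is a linear combination of $f_{it'}$ and
$f_{-it'}$. By symmetry of $f_s$,
$$f_s(x'^{-1}yx)=k_s(x',yx)\,k_s(x,y^{-1})\,f_s(y),$$
and $k_s(x',yx)-k_s(x',y)\to0$ as $|y|\to\infty$. So \eqref{projection} is a
linear combination of limits of the two integrals
$$\int k_{\pm it'}(x',\cdot)\otimes k_{\pm it'}(x,\cdot)\,
d\kappa_\eps^{\pm t'}.$$
Pass to a sequence $\eps\to0$ along which both measures converge, and apply
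Proposition \ref{orthogonality}.

If $t'\ne t$, both limits vanish and $\Pi=0$. Thus $\la$ is an eigenvalue of
$\pi_t(\mu)$ but not of $\pi_{t'}(\mu)$, and the two representations are
inequivalent.

If $t'=t$, only the lower sign contributes. By Proposition \ref{measure},
\eqref{projection} equals $b\,\varphi_t(x)\varphi_t(x')$ for a constant $b$.
Taking $x=x'=e$ gives $b=1$. So $\Pi$ is the projection onto $\C\one$. An
operator commuting with $\pi_t(\G)$ commutes with $\Pi$, and therefore acts on
the cyclic vector $\one$ by a scalar. Hence $\pi_t$ is irreducible.

By \eqref{eigen} and Proposition \ref{cyclic}, the restrictions of $\pi_t^+$
and $\pi_t^-$ to $\G$ have cyclic vectors with the same coefficient. Both are
thus equivalent to $\pi_t$, which gives two perfect realizations. An
equivalence of $\cp$-representations from $\pi_t^+$ to $\pi_t^-$ would be
multiplication by a function $h$ with $|h|=1$ and
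$$h(\om)k_{it}(x,\om)=k_{-it}(x,\om)h(x^{-1}\om).$$
The nonzero measure $\sigma=hm_t$ would then satisfy
$x_*\sigma=k_{it}(x,\cdot)^2\sigma$, contrary to Lemma \ref{rigidity}.

The upper bound for the growth follows from \eqref{abel}. For the lower bound,
\eqref{eigen} and \eqref{damping} give
$$1=(z-\la)\sum_yF_z(y)\varphi_t(y)
\le C\eps\sum_y|f_{it}(y)\varphi_t(y)|e^{-c\eps|y|}.$$
Now apply the Cauchy--Schwarz inequality and \eqref{abel}.
\end{proof}

It remains to assemble the $\pi_t$. Recall that $I=[\rho-s_0^2,\rho]$, with
the final value of $s_0$. The functions $\varphi_t(x)$ are continuous in $t$.
So the sections $t\mapsto\pi_t(x)\one$ make the spaces $L^2(\Om,m_t)$ into a
measurable field.

\begin{thm}[Plancherel formula]\label{plancherel}
For finitely supported $g$, send $E(I)g$ to the section
$t\mapsto\pi_t(g)\one$. This map extends to a unitary operator
$$E(I)\,\ell^2(\G)\longrightarrow
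\int_{(0,s_0)}^\oplus L^2(\Om,m_t)\;2t\,p_t(e)\,dt.$$
It carries the left regular representation to $\int^\oplus\pi_t$, and carries
$P$ to multiplication by $\rho-t^2$.
\end{thm}
\begin{proof}
By \eqref{density} and \eqref{eigen},
\begin{align*}
\|E(I)g\|^2&=\sum_{x,x'}g(x)\overline{g(x')}\int_0^{s_0}p_t(x'^{-1}x)\,2t\,dt\\
&=\int_0^{s_0}\|\pi_t(g)\one\|^2\,2t\,p_t(e)\,dt.
\end{align*}
So the map is well defined and isometric. It clearly intertwines the two
actions of $\G$. Since $\pi_t(g*\mu)\one=(\rho-t^2)\pi_t(g)\one$, it carries
$P$ to multiplication by $\rho-t^2$. Its closed range is therefore invariant
under multiplication by all bounded measurable functions of $t$. The range
contains the sections $\pi_t(x)\one$, which are total in every fibre by
Proposition \ref{cyclic}. Hence the map is onto.
\end{proof}

\end{document}
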